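\documentclass[11pt, a4paper]{amsart}
\usepackage{amssymb, amsmath, amsthm}
\usepackage[a4paper,left=25mm,right=25mm,top=30mm,bottom=30mm]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Units in group rings and the cohomology of cyclic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
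\keywords{Prime Graph Question, Zassenhaus conjecture, integral group rings, partial augmentations, group cohomology}
\subjclass[2020]{16U60, 20C05, 20C11, 20J06}

\begin{document}

\begin{abstract}
We give a short proof of the theorem of Eisele and Margolis on units of order $2p$ in $\Z G$, where $G$ is almost simple with socle $\PSL(2,p^f)$ and $p^f\equiv\pm3 \pmod 8$. Block theory and computations modulo $4$ are replaced by one cohomological observation about lattices for the direct product of $G$ with a group of prime order. This observation needs no information about $G$. The same proof therefore answers the Prime Graph Question affirmatively for all finite groups, and shows that normalized units of prime order are rationally conjugate to group elements.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a finite group and let $V(\Z G)$ be the group of normalized units of its integral group ring, that is, the units whose coefficients add up to $1$. A long-standing theme in the study of $V(\Z G)$ is how closely its torsion elements resemble the elements of $G$ (see \cite{Sehgal, Survey}). Zassenhaus conjectured that each of them is conjugate in $\Q G$ to an element of $G$. This is false \cite{EMcounter}, but a weaker problem, posed by Kimmerle \cite{Kimmerle}, has remained open.

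\medskip
\noindent\textbf{Prime Graph Question.} Let $r$ and $s$ be distinct primes. Must $G$ have an element of order $rs$ whenever $V(\Z G)$ has one?
\medskip

The answer is known to be positive for solvable groups \cite{Kimmerle} and when one of the two primes divides $|G|$ exactly once \cite{CM}. Kimmerle and Konovalov reduced the question to almost simple groups \cite{KK}, and these have since been attacked family by family. For a recent equivalent formulation see \cite{Verbeken}. In the family $\PSL(2,q)$ the difficult units are those of order divisible by the defining characteristic. Our first aim is a simple proof of the main result of Eisele and Margolis on such units \cite[Theorem~1.1]{EM}, in the following form.

\begin{theorem}\label{th:Order2p}
Let $q\equiv\pm3\pmod 8$ be a power of the prime $p$, and let $G$ be an almost simple group with socle $\PSL(2,q)$. Then $V(\Z G)$ has an element of order $2p$ if and only if $G$ has one, and this happens if and only if $p$ divides $[G:\PSL(2,q)]$.
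\end{theorem}

In the arXiv version of \cite{EM} the non-existence of units of order $2p$ is asserted with no condition on the index. The condition cannot be omitted: the group $\Aut(\PSL(2,27))$ itself has elements of order $6$. The result from which the assertion is deduced there, \cite[Proposition~4.4]{EM}, has the form of our first equivalence. Theorem~\ref{th:Order2p} proves the assertion in every case in which it is true.

Our argument does not use the structure of $G$ until the very last step, where we check whether $G$ has an element of order $2p$. What it proves is the following.

\begin{theorem}\label{th:PQ}
The Prime Graph Question has a positive answer for every finite group.
\end{theorem}

This includes \cite[Theorem~1.2]{EM}. As a by-product we obtain a case of the Zassenhaus conjecture which was proved in \cite{EMdefect} for primes dividing $|G|$ exactly once.

\begin{theorem}\label{th:ZC}
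Let $G$ be a finite group. Every element of prime order in $V(\Z G)$ is conjugate in $\Q G$ to an element of $G$.
\end{theorem}

The proof in \cite{EM} refines the lattice method of \cite{BM}. It starts from the decomposition matrix of a block with dihedral defect group, describes part of that block as an explicit order, and compares involutions acting on its lattices modulo $4$. We use no blocks and no character tables. Instead, given a unit $t$ of prime order $r$, we let $\langle t\rangle\times G$ act on the $r$-adic group ring by left and right multiplication. The character of each indecomposable summand, restricted to $\{t\}\times G$, turns out to be supported on a single $r$-section of $G$. The augmentation map is non-zero on just one summand, and the theorems follow.

Several ingredients come from earlier work. The two-sided action is a classical tool \cite[\S38]{Sehgal}, and Hertweck \cite[Proposition~2.2]{Hertweck} used it to show that partial augmentations vanish by testing projectivity on a subgroup of prime order. Splitting the group ring along the eigenvalues of the $r'$-part of a unit is also the starting point in \cite{EM}. Our key step, Proposition~\ref{prop:key}, is suggested by the theory of support varieties. By Carlson's connectedness theorem \cite{Carlson}, the variety of a non-projective indecomposable periodic module is a single line, and by Quillen's stratification \cite{Quillen}, non-conjugate subgroups of order $r$ give different lines. We prove what we need directly and use neither theorem. The new point is the application of this idea to torsion units.

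\section{Basic facts and notation}

From now on $G$ is any finite group and $r$ is a prime. We let $R$ be the ring of integers in a finite extension of $\Q_r$, with residue field $k$. We say that a lattice is \emph{projective over} a subgroup $H$ if its restriction is a projective $RH$-module.

The $r$-part of an element $g$ of finite order is written $g_r$. Two elements of $G$ lie in the same \emph{$r$-section} if their $r$-parts are conjugate. The $r$-sections partition $G$, and each is a union of conjugacy classes. The section of $1$ is the set $G_{r'}$ of elements of order prime to $r$.

\subsection{Torsion units in integral group rings}
For $a=\sum_{g\in G} a_gg$ in $\Z G$ or $RG$, and for $X\subseteq G$, put
\[
\eps_X(a)=\sum_{g\in X}a_g .
\]
Thus $\eps=\eps_G$ is the augmentation homomorphism. If $X$ is the conjugacy class of $g$, we write $\eps_g(a)$ for $\eps_X(a)$ and call it a \emph{partial augmentation} of $a$.

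\begin{theorem}\label{th:basic}
Let $u\in V(\Z G)$ have finite order $n>1$.
\begin{enumerate}
\item[(i)] $\eps_1(u)=0$ (Berman--Higman) \cite[(1.4)]{Sehgal}.
\item[(ii)] $\eps_g(u)=0$ unless the order of $g$ divides $n$ \cite[Theorem~2.3]{Hertweck}.
\end{enumerate}
\end{theorem}

\subsection{Lattices and cohomology}
For a finite group $H$ and an $H$-module $N$, let $N^H$ be the set of fixed points and let $\Tr_H\colon N\to N^H$ be the map $a\mapsto\sum_{h\in H}ha$. We use four textbook facts.
\begin{enumerate}
\item[(F1)] The endomorphism ring of an indecomposable $RH$-lattice is local \cite[\S6]{CR}.
\item[(F2)] Let $M$ be an $RH$-lattice and let $H$ act on $A=\End_R(M)$ by conjugation. Then $\Tr_H(A)$ is an ideal of $A^H$, and it contains $\id_M$ if and only if $M$ is projective (Higman's criterion) \cite[\S19]{CR}.
\item[(F3)] If $H$ is cyclic with a chosen generator, then for $n\geq1$ there is an isomorphism $H^{2n}(H,N)\cong N^H/\Tr_H(N)$ which is natural in $N$ \cite[VIII, \S4]{Serre}.
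\item[(F4)] If $L$ is normal in $H$ and $H^i(L,N)=0$ for all $i>0$, then inflation $H^m(H/L,N^L)\to H^m(H,N)$ is bijective for all $m\geq1$ \cite[VII, \S6]{Serre}.
\end{enumerate}

The next two lemmas are also known, and we include their proofs. The first is the argument behind Theorem~\ref{th:basic}(ii).

\begin{lemma}\label{lem:zeros}
Let $\langle h\rangle$ be a finite cyclic group of order divisible by $r$. If an $R\langle h\rangle$-lattice $M$ is projective over the subgroup of order $r$, then $h$ has trace $0$ on $M$.
\end{lemma}
\begin{proof}
Let $h_r$ have order $rn$. The space $\bar M=k\otimes_RM$ is free over $k\langle h_r^n\rangle$, so the kernel of $(h_r-1)^n=h_r^n-1$ on it has dimension $\frac1r\dim\bar M$. A Jordan block of $h_r$ has size $j\leq rn$ and contributes $\min(j,n)\geq j/r$ to this dimension, with equality only for $j=rn$. So all blocks have size $rn$. Hence $\bar M$, and with it $M$, is free over $\langle h_r\rangle$, and $M$ is projective over $\langle h\rangle$. The character of a projective lattice vanishes on elements of order divisible by $r$ \cite[(19.27)]{CR}.
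\end{proof}

Fix a cyclic group $T=\langle z\rangle$ of order $r$. For $x\in G$ with $x^r=1$, including $x=1$, let $\iota_x\colon T\to G$ be the homomorphism sending $z$ to $x$. The second lemma is a variant of a theorem of Swan \cite{Swan}. Its proof uses the Chern classes $c_n(V)\in H^{2n}(G,\Z)$ of a complex representation $V$ \cite[Appendix]{Atiyah}. These commute with pull-back, the total class $1+c_1+c_2+\cdots$ turns direct sums into products, and $c_1$ is an isomorphism from the group of linear characters onto $H^2(G,\Z)$.

\begin{lemma}\label{lem:chern}
Let $x,y\in G$ be non-conjugate with $x^r=y^r=1$. Then there are $n\geq1$ and $\eta\in H^{2n}(G,\Z)$ such that $\iota_x^*\eta\neq\iota_y^*\eta$ in $H^{2n}(T,\Z)\cong\Z/r\Z$.
\end{lemma}
\begin{proof}
Choose a complex representation $V$ of $G$ whose character takes different values at $x$ and $y$, so that $\iota_x^*V\not\cong\iota_y^*V$. Let $\lambda$ be a faithful linear character of $T$. Then $H^*(T,\Z)=\Z[\gamma]/(r\gamma)$ with $\gamma=c_1(\lambda)$. The representation $\bigoplus_{j=0}^{r-1}m_j\lambda^j$ has total Chern class $\prod_{j=1}^{r-1}(1+j\gamma)^{m_j}$. By unique factorization in $\mathbb F_r[\gamma]$, this class and the dimension determine all the $m_j$. So $\iota_x^*V$ and $\iota_y^*V$ have different total Chern classes, and $\eta=c_n(V)$ works for some $n\geq1$.
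\end{proof}

\section{Separating sections}

Put $\Gamma=T\times G$ and identify $G$ with $1\times G$. For $x\in G$ with $x^r=1$, let $T_x=\langle(z,x)\rangle$. This is a subgroup of order $r$ in $\Gamma$. The idea of the following proof is that a cohomology class of $G$ gives rise to an endomorphism which looks like one scalar from $T_x$ and like a different scalar from $T_y$.

\begin{proposition}\label{prop:key}
Let $M$ be an indecomposable $R\Gamma$-lattice which is projective over $G$. Let $x,y\in G$ be non-conjugate with $x^r=y^r=1$. Then $M$ is projective over $T_x$ or over $T_y$.
\end{proposition}
\begin{proof}
Let $\Gamma$ act on $A=\End_R(M)$ by conjugation. The ring $E=A^\Gamma$ is local by (F1). Since $M$ is projective over $G$, so is $A\cong M\otimes_RM^*$, and therefore $H^i(G,A)=0$ for $i>0$.

Take $\eta\in H^{2n}(G,\Z)$ as in Lemma~\ref{lem:chern}. Let $\theta\in H^{2n}(\Gamma,A)$ be its image under the map induced by the projection $\Gamma\to G$ and the unit map $\Z\to A$. By (F4) and (F3), $\theta$ is the inflation of a class
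\[
\beta\in H^{2n}(T,A^G)\cong E/\Tr_T(A^G).
\]
Choose $b\in E$ representing $\beta$.

Let $w\in\{x,y\}$, and let $a_w\in\Z$ represent $\iota_w^*\eta$. Identify $T$ with $T_w$ by $z\mapsto(z,w)$. We compute the restriction of $\theta$ to $T_w$ in two ways, as an element of
\[
H^{2n}(T_w,A)\cong A^{T_w}/\Tr_{T_w}(A).
\]
The composite $T\cong T_w\hookrightarrow\Gamma\to T$ is the identity. So the restriction is the image of $\beta$ under the inclusion $A^G\subseteq A$, and it is represented by $b$. The composite $T\cong T_w\hookrightarrow\Gamma\to G$ is $\iota_w$. So the restriction is also the image of $\iota_w^*\eta$ under $\Z\to A$, and it is represented by $a_w\id_M$. Hence
\begin{equation}\label{eq:key}
b-a_w\id_M\in\Tr_{T_w}(A)\qquad\text{for } w\in\{x,y\}.
\end{equation}

Both elements in \eqref{eq:key} lie in $E$. Their difference is a unit, because $a_x\not\equiv a_y\pmod r$. As $E$ is local, one of them is a unit of $E$. For this $w$ the ideal $\Tr_{T_w}(A)$ of $A^{T_w}\supseteq E$ contains $\id_M$, and $M$ is projective over $T_w$ by (F2).
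\end{proof}

We now translate this into a statement about partial augmentations.

\begin{proposition}\label{prop:section}
Let $t\in RG$ satisfy $t^r=1$, let $\Lambda$ be the centralizer of $t$ in $RG$, and let $e$ be a primitive idempotent of $\Lambda$. Then all $g\in G$ with $\eps_g(et)\neq0$ lie in a single $r$-section.
\end{proposition}
\begin{proof}
Make $M=eRG$ into an $R\Gamma$-lattice by $(z^i,g)\cdot m=t^img^{-1}$. It is projective over $G$, being a direct summand of $RG$. Its $R\Gamma$-endomorphisms are the left multiplications by elements of $e\Lambda e$, so it is indecomposable. The trace of $(z,g)$ on $M$ is the trace of $m\mapsto etmg^{-1}$ on $RG$. In the basis $G$ this is
\[
\sum_{h\in G}(et)_{hgh^{-1}}=|C_G(g)|\,\eps_g(et).
\]

Suppose that $\eps_g(et)\neq0$ and put $x=g_r$, so that $(z,g)$ has $r$-part $(z,x)$. By Lemma~\ref{lem:zeros}, $M$ is not projective over the subgroup of order $r$ in $\langle(z,x)\rangle$. If $x^r\neq1$, this subgroup lies in $G$, which is impossible. So $x^r=1$ and $M$ is not projective over $T_x$. By Proposition~\ref{prop:key} this can happen for $x$ in at most one conjugacy class.
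\end{proof}

\section{Applications}

\subsection{General results}
Summed over $r$-sections, the coefficients of a unit whose $r$-part has order $r$ behave like those of a group element.

\begin{theorem}\label{th:sections}
Let $u\in V(\Z G)$ be a torsion unit whose $r$-part has order $r$. Then there is an $r$-section $S_1\neq G_{r'}$ such that $\eps_{S_1}(u)=1$, while $\eps_S(u)=0$ for every other $r$-section $S$. In particular $\eps_{G_{r'}}(u)=0$.
\end{theorem}
\begin{proof}
Write $u=tv$, where $t$ and $v$ are powers of $u$ of orders $r$ and $m$, with $r\nmid m$. Choose $R$ to contain the $m$-th roots of unity, and let $\Lambda$ be the centralizer of $t$ in $RG$. The elements $\frac1m\sum_{j=0}^{m-1}\zeta^{-j}v^j$, where $\zeta^m=1$, are orthogonal idempotents of $\Lambda$ with sum $1$. Decomposing them further, we get orthogonal primitive idempotents $e_1,\dots,e_l$ of $\Lambda$ with sum $1$, and roots of unity $\zeta_i$ with $ve_i=\zeta_ie_i$. Thus
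\begin{equation}\label{eq:decomp}
t=\sum_{i=1}^l e_it,\qquad u=\sum_{i=1}^l\zeta_ie_it .
\end{equation}
The $\eps(e_i)$ are orthogonal idempotents of $R$ with sum $1$. So we may assume that $\eps(e_1)=1$ and $\eps(e_i)=0$ for $i>1$. Then $\zeta_1=\eps(ve_1)=1$.

By Proposition~\ref{prop:section}, for each $i$ there is an $r$-section $S_i$ such that $\eps_S(e_it)=0$ for all $r$-sections $S\neq S_i$. It follows that $\eps_{S_i}(e_it)=\eps(e_it)=\eps(e_i)$. For $i>1$ we therefore have $\eps_S(e_it)=0$ for every $S$, and \eqref{eq:decomp} gives
\[
\eps_S(u)=\eps_S(e_1t)=\eps_S(t)=
\begin{cases}1&\text{if }S=S_1,\\0&\text{otherwise.}\end{cases}
\]
Finally, $\eps_{G_{r'}}(t)=0$ by Theorem~\ref{th:basic}, so $S_1\neq G_{r'}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:PQ}]
Let $u\in V(\Z G)$ have order $rs$, where $r$ and $s$ are distinct primes. Let $\sigma_n$ be the sum of the coefficients of $u$ at the elements of order $n$. By Theorem~\ref{th:basic} we have $\sigma_n=0$ unless $n\in\{r,s,rs\}$. Theorem~\ref{th:sections}, applied to each of the two primes, gives
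\[
\sigma_s=\eps_{G_{r'}}(u)=0\qquad\text{and}\qquad\sigma_r=\eps_{G_{s'}}(u)=0.
\]
Hence $\sigma_{rs}=\eps(u)=1$, and $G$ has an element of order $rs$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:ZC}]
Let $u$ have order $r$. By Theorem~\ref{th:basic}, its non-zero partial augmentations occur at elements of order $r$, and each $r$-section contains at most one class of such elements. So $u$ has exactly one non-zero partial augmentation, by Theorem~\ref{th:sections}. By \cite[Theorem~2.5]{MRSW}, a torsion element $u$ of $V(\Z G)$ is conjugate in $\Q G$ to an element of $G$ if, for every divisor $d$ of its order, $u^d$ has only one non-zero partial augmentation. Here these powers are $u$ and $1$.
\end{proof}

\subsection{Applications for $\PSL(2,p^f)$}
Let $q=p^f>3$ be odd. Then $\Aut(\PSL(2,q))=\PGL(2,q)\rtimes\langle\phi\rangle$, where $\phi$ is the Frobenius automorphism, of order $f$, and $\Out(\PSL(2,q))\cong C_2\times C_f$ \cite[Section~3.3.4]{Wilson}.

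\begin{proof}[Proof of Theorem~\ref{th:Order2p}]
Write $q=p^f$ and $L=\PSL(2,q)$. As $q\equiv\pm3\pmod8$, both $p$ and $f$ are odd. The first equivalence is Theorem~\ref{th:PQ} for the primes $2$ and $p$. It remains to decide when $G$ has an element of order $2p$.

Suppose that $p$ does not divide $[G:L]$. The index of the normal subgroup $G\cap\PGL(2,q)$ in $G$ divides both $f$ and $[G:L]$, so it is prime to $2p$. An element of order $2p$ in $G$ would therefore lie in $\PGL(2,q)$. But every non-trivial element of $\PGL(2,q)$ is either unipotent, of order $p$, or semisimple, of order prime to $p$. So there is no such element.

Suppose that $p$ divides $[G:L]$. Then $G/L$ contains the unique subgroup of order $p$ in $\Out(L)$, so $\phi^{f/p}\in G$. This element has order $p$ and centralizes the subgroup $\PSL(2,p)$ of $L$, which has even order. So $G$ has an element of order $2p$.
\end{proof}

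\begin{remark}
Theorem~\ref{th:PQ} also excludes normalized units of order $6$ for $\PSL(2,64)$ and $\PSL(2,81)$, the two cases singled out at the end of \cite{EM}. Theorem~\ref{th:sections} deals with one prime at a time. We make no claim about the Spectrum Problem, which asks whether the order of every torsion element of $V(\Z G)$ is the order of an element of $G$.
\end{remark}

\begin{thebibliography}{MRSW87}

\bibitem[Ati61]{Atiyah} M.~F. Atiyah, \emph{Characters and cohomology of finite groups}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{9} (1961), 23--64.

\bibitem[BM17]{BM} A.~B\"achle and L.~Margolis, \emph{Rational conjugacy of torsion units in integral group rings of non-solvable groups}, Proc. Edinb. Math. Soc. (2) \textbf{60} (2017), 813--830.

\bibitem[CM21]{CM} M.~Caicedo and L.~Margolis, \emph{Orders of units in integral group rings and blocks of defect 1}, J. Lond. Math. Soc. (2) \textbf{103} (2021), 1515--1546.

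\bibitem[Car84]{Carlson} J.~F. Carlson, \emph{The variety of an indecomposable module is connected}, Invent. Math. \textbf{77} (1984), 291--299.

\bibitem[CR81]{CR} C.~W. Curtis and I.~Reiner, \emph{Methods of representation theory, Vol.~I}, Wiley, New York, 1981.

\bibitem[EM18]{EMcounter} F.~Eisele and L.~Margolis, \emph{A counterexample to the first Zassenhaus conjecture}, Adv. Math. \textbf{339} (2018), 599--641.

\bibitem[EM22]{EMdefect} F.~Eisele and L.~Margolis, \emph{Units in blocks of defect 1 and the Zassenhaus conjecture}, arXiv:2212.06634.

\bibitem[EM24]{EM} F.~Eisele and L.~Margolis, \emph{Units in group rings and blocks of Klein four or dihedral defect}, arXiv:2412.09525.

\bibitem[Her06]{Hertweck} M.~Hertweck, \emph{Partial augmentations and Brauer character values of torsion units in group rings}, arXiv:math/0612429.

\bibitem[Kim06]{Kimmerle} W.~Kimmerle, \emph{On the prime graph of the unit group of integral group rings of finite groups}, Groups, rings and algebras, Contemp. Math. \textbf{420}, Amer. Math. Soc., 2006, 215--228.

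\bibitem[KK17]{KK} W.~Kimmerle and A.~Konovalov, \emph{On the Gruenberg--Kegel graph of integral group rings of finite groups}, Internat. J. Algebra Comput. \textbf{27} (2017), 619--631.

\bibitem[MRSW87]{MRSW} Z.~Marciniak, J.~Ritter, S.~K. Sehgal and A.~Weiss, \emph{Torsion units in integral group rings of some metabelian groups, II}, J. Number Theory \textbf{25} (1987), 340--352.

\bibitem[MdR18]{Survey} L.~Margolis and \'A.~del R\'io, \emph{Finite subgroups of group rings: a survey}, arXiv:1809.00718.

\bibitem[Qui71]{Quillen} D.~Quillen, \emph{The spectrum of an equivariant cohomology ring, I, II}, Ann. of Math. (2) \textbf{94} (1971), 549--572, 573--602.

\bibitem[Seh93]{Sehgal} S.~K. Sehgal, \emph{Units in integral group rings}, Longman, Harlow, 1993.

\bibitem[Ser79]{Serre} J.-P. Serre, \emph{Local fields}, Graduate Texts in Mathematics \textbf{67}, Springer, New York, 1979.

\bibitem[Swa60]{Swan} R.~G. Swan, \emph{The nontriviality of the restriction map in the cohomology of groups}, Proc. Amer. Math. Soc. \textbf{11} (1960), 885--887.

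\bibitem[Ver26]{Verbeken} B.~Verbeken, \emph{The $N$-Prime Graph Question is equivalent to the Prime Graph Question}, arXiv:2607.29105.

\bibitem[Wil09]{Wilson} R.~A. Wilson, \emph{The finite simple groups}, Graduate Texts in Mathematics \textbf{251}, Springer, London, 2009.

\end{thebibliography}

\end{document}
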